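\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\Int}{int}
\let\e=\varepsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\numberwithin{equation}{section}

\begin{document}

\title[Infinitely many proper geodesics]{Every complete Riemannian plane has infinitely many proper geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete Riemannian plane, and indeed every complete noncompact Riemannian surface, has infinitely many proper geodesics. This answers a question posed by V.~Bangert in 1981. There are uncountably many unless the surface has finite topology and each end is encircled by arbitrarily short loops. An example shows that a plane may have only countably many.
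\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

From every point of a complete, noncompact Riemannian manifold $M$ some geodesic runs off to infinity. It is much harder to find geodesics that do so in both directions.

\begin{definition}
A geodesic $c\colon\R\to M$ is proper, or escaping, if $c^{-1}(K)$ is compact for every compact set $K\subset M$.
\end{definition}

If $M$ has two ends, a proper geodesic is obtained as a limit of shortest paths. On a plane this method fails in general. The existence problem for planes was raised by S.~Cohn-Vossen \cite{CV36} in 1936. It was solved in 1981 by V.~Bangert \cite{Ban81a}, who found one proper, injective geodesic on every complete plane. His article ends with the following question, see also \cite[Section 1]{CDL19}:

\begin{question}\label{Q1}
Does every complete Riemannian plane have infinitely many proper geodesics?
\end{question}

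Affirmative answers are known under assumptions on the curvature, see Section \ref{sec6}. The results recalled there produce injective geodesics. This approach cannot work in general, since Bangert and S.~Suhr \cite{BS22} have constructed a complete plane with only two injective geodesics. Our main result answers Question \ref{Q1} with no assumption on the metric or on the topology:

\begin{thm}\label{T1}
Every complete, noncompact Riemannian surface has infinitely many proper geodesics.
\end{thm}

For most surfaces we prove more. To state the result we need some terminology.

\begin{definition}
An end of a surface $M$ is cylindrical if it has a closed neighborhood $E$ homeomorphic to $S^1\times[0,\infty)$. Let $\ell(E)$ be the infimum of the lengths of the loops in $E$ that are not contractible in $E$. The end is thin if $\ell(E)=0$, and thick if $\ell(E)>0$.
\end{definition}

\noindent This distinction does not depend on $E$, because the lengths of the noncontractible loops meeting a given compact set have a positive lower bound.

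\begin{thm}\label{T2}
Let $M$ be a complete, noncompact Riemannian surface with only countably many proper geodesics. Then $M$ is homeomorphic to a closed surface with finitely many points removed, and all its ends are thin.
\end{thm}

\noindent In particular there are uncountably many proper geodesics if the injectivity radius of $M$ is positive. In general, ``infinitely many'' cannot be improved in Theorem \ref{T1}, even for the plane:

\begin{proposition}\label{P1}
There exists a complete Riemannian plane with only countably many proper geodesics.
\end{proposition}

The proofs start from an observation of ergodic theory: if there are few proper geodesics, then almost every geodesic is recurrent. In Section \ref{sec2} we use recurrent geodesics to build convex barriers. Theorem \ref{T2} is proved in Sections \ref{sec3} and \ref{sec4} by minimizing length between such barriers. In Section \ref{sec5} we treat thin ends and prove Theorem \ref{T1}. There we show that a finite number of proper geodesics would force the existence of further ones, which make a long excursion into the end and come back before they finally escape. The idea of letting a finiteness assumption take the place of transversality in such a construction is due to E.~S\'er\'e \cite{Se92}, see also \cite{CZR91}. Proposition \ref{P1} is proved in the appendix.

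In what follows $M$ is a connected, noncompact surface without boundary, with a complete smooth Riemannian metric and distance $d$. Geodesics have unit speed and are counted up to the reparameterizations $t\mapsto\pm t+t_0$. We write $c_v$ for the geodesic with initial vector $v$, and $L(\gamma)$ for the length of a curve $\gamma$.

\section{Recurrence and balanced nets}\label{sec2}

A unit vector $v$ is \emph{recurrent} if it is an accumulation point of $\dot c_v(t)$ both for $t\to\infty$ and for $t\to-\infty$. We call $M$ \emph{conservative} if almost every unit vector is recurrent, with respect to the Liouville measure $m$ on the unit tangent bundle $SM$. The first lemma goes back to E.~Hopf \cite{Ho37}.

\begin{lemma}\label{L2.1}
If $M$ has only countably many proper geodesics, then $M$ is conservative.
\end{lemma}

\begin{proof}
Let $\varphi$ be the time-one map of the geodesic flow. For an open set $V\subset SM$ let $W$ be the set of $v\in V$ with $\varphi^n(v)\notin V$ for all $n\ge1$. The sets $\varphi^n(W)$, $n\in\Z$, are pairwise disjoint. So for every compact $K\subset SM$ we have
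\[
\int_W\#\{n\in\Z\,|\,\varphi^n(v)\in K\}\,dm(v)=\sum_{n\in\Z}m(K\cap\varphi^n(W))\le m(K)<\infty .
\]
Hence $c_v$ is proper for almost every $v\in W$, and our assumption gives $m(W)=0$. Now let $V$ run through a countable base of $SM$, and repeat the argument with $\varphi^{-1}$.
\end{proof}

By a \emph{convex polygon} we mean a connected Riemannian surface $P$, complete in its length metric $d_P$, whose boundary is empty or piecewise geodesic with interior angles in $(0,\pi]$. It need not be compact. Coverings of convex polygons are convex polygons. We use the following standard facts.
\begin{itemize}
\item[(P1)] Any two points of $P$ are joined by a shortest path. It is a geodesic, and either it is contained in $\partial P$ or it meets $\partial P$ at most in its endpoints.
\item[(P2)] Any two different ends of $P$ are joined by a proper geodesic $\R\to P$, obtained as a limit of shortest paths.
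\end{itemize}
A \emph{net} in $P$ is the union $G$ of a locally finite family of compact geodesic arcs. Near each of its points $x$ a net consists of finitely many arcs issuing from $x$. These cut a small ball about $x$ into sectors.

\begin{definition}
A net $G\subset P$ is balanced if at every point of $G\cap\Int P$ all these sectors have angle at most $\pi$.
\end{definition}

A locally finite union of balanced nets is balanced. A balanced net $G$ remains balanced if we add a geodesic arc with both endpoints in $G\cup\partial P$.

Let $G$ be balanced, let $U$ be a component of $\Int P\setminus G$, and let $\hat U$ be the completion of $U$ in its length metric. Under the natural map $\hat U\to P$ the preimage of a small closed ball is a finite union of closed sectors of angle at most $\pi$, or a copy of the ball. Therefore:
\begin{itemize}
\item[(P3)] $\hat U$ is a convex polygon with interior $U$, and the map $\hat U\to P$ is proper.
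\end{itemize}

\begin{lemma}\label{L2.3}
Let $M$ be conservative and let $K\subset M$ be compact. Then there is a compact, connected, balanced net $G\subset M$ such that no unbounded component of $M\setminus G$ meets $K$.
\end{lemma}

\begin{proof}
Take a compact smooth domain containing $K$ in its interior. Approximate its boundary circles by closed broken geodesics with a genuine corner at each vertex. Their union separates $K$ from the complement of a compact set. Prolong all sides slightly, so that consecutive sides cross transversally at interior points. The crossings and the separation property persist under small perturbations of the sides. Since recurrent vectors are dense, we may assume that every side lies on a recurrent geodesic.

The geodesic containing a given side then crosses the interior of the next side at arbitrarily large positive and negative times. Prolong each side in both directions up to such a crossing. Every point of the resulting net is an interior point of one of its arcs, so the net is balanced. Finally, join its components by geodesic arcs.
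\end{proof}

A \emph{convex cylinder} is a closed neighborhood $C\cong S^1\times[0,\infty)$ of a cylindrical end of $M$ that is a convex polygon. Such neighborhoods of infinity were used in \cite{Ban80}.

\begin{lemma}\label{L2.4}
Let $M$ be conservative and $\e>0$. Then every neighborhood of a cylindrical end contains a convex cylinder $C$, belonging to this end, with $L(\partial C)<\ell(C)+\e$.
\end{lemma}

\begin{proof}
We may assume that the given neighborhood $E$ is identified smoothly with $S^1\times[0,\infty)$. Apply Lemma \ref{L2.3} to a compact neighborhood of $\partial E$, and let $U$ be the component of $M\setminus G$ that contains the end. Then $\overline U\subset\Int E$. Since $G$ is connected, so are $M\setminus U$ and $E\setminus U$. Hence $U$ is an open annulus and $\hat U\cong S^1\times[0,\infty)$.

Choose $z$ so large that $S^1\times[z,\infty)\subset U$ and that the compact set $A=\hat U\setminus(S^1\times(z,\infty))$ contains a noncontractible loop of length less than $\ell(\hat U)+\e$. Let $\tau$ be a shortest loop among the noncontractible loops in $\hat U$ that meet $A$, and let $x\in\tau\cap A$. As a shortest noncontractible loop based at $x$, the curve $\tau$ is a simple geodesic loop. Let $C\subset\hat U$ be the closed region between $\tau$ and the end.

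Suppose $\tau$ has a corner at $x$. Then $\tau\cap A=\{x\}$, for otherwise we could shorten $\tau$ near $x$ and it would still meet $A$. So $x\in S^1\times\{z\}$ and $C\subset S^1\times[z,\infty)$, and the angle of $C$ at $x$ is at most $\pi$. If $\tau$ has no corner, then it is a closed geodesic which lies in $U$ or equals $\partial\hat U$. In the latter case its image in $E$ has no transversal self-intersection, since the crossing branch would enter $U$. It is then a simple closed geodesic bounding $U$.

In all cases $C$ is a convex cylinder in $E$, and $L(\tau)<\ell(\hat U)+\e\le\ell(C)+\e$.
\end{proof}

\section{Thick ends}\label{sec3}

In this section we prove:

\begin{proposition}\label{P3.1}
Let $M$ be conservative and let $C$ be a convex cylinder with $\ell(C)>0$. Then $C$ contains uncountably many proper geodesics.
\end{proposition}

Let $\Pi\colon\tilde C\to C$ be the universal covering, and let $T$ generate the deck group. We picture $\tilde C$ as a closed upper half-plane on which $T$ acts by translation to the right. For a convex cylinder $C'\subset C$ we identify $\tilde C'$ with $\Pi^{-1}(C')$. A set $A\subset\tilde C$ is called \emph{tame} if $A\cap\Pi^{-1}(K)$ is bounded for every compact $K\subset C$. A proper curve in a tame set projects to a proper curve.

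The plan is to find a tame balanced net that reaches infinity but does not touch $\partial\tilde C$. Shortest paths passing underneath such a net cannot slide off to infinity. The net is built from the geodesics given by the next lemma, whose functions $b_\lambda$ are modelled on the Busemann functions of Aubry--Mather theory, cf.\ \cite{Ban94}.

\begin{lemma}\label{L3.2}
Let $C$ be a convex cylinder and $|\lambda|<\ell(C)$. There is a $1$-Lipschitz function $b_\lambda\colon\tilde C\to\R$ with $b_\lambda\circ T=b_\lambda+\lambda$ such that from every $x\in\tilde C$ there starts a geodesic $\rho\colon[0,\infty)\to\tilde C$ with
\begin{equation}\label{E3.1}
b_\lambda(\rho(t))=b_\lambda(x)+t\quad\text{for all }t\ge0 .
\end{equation}
For every such $\rho$ the curve $\Pi\circ\rho$ is proper.
\end{lemma}

\begin{proof}
Put $\ell=\ell(C)$. A loop in $C$ in general position splits into simple loops, each of winding number $0$ or $\pm1$. Hence $d_{\tilde C}(x,T^kx)\ge|k|\ell$ for all $x$ and $k$. Choose $q_n\in\tilde C$ such that $\Pi(q_n)$ tends to infinity, and set
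\[
u_n(x)=\max_{k\in\Z}\big(\lambda k-d_{\tilde C}(x,T^kq_n)\big).
\]
The maximum exists because $|\lambda|<\ell$. The function $u_n$ is $1$-Lipschitz and $u_n\circ T=u_n+\lambda$. If $k$ realizes the maximum, then $u_n$ grows at unit rate along a shortest path from $x$ to $T^kq_n$. The lengths of these paths tend to infinity with $n$. After adding constants, a subsequence of the $u_n$ converges locally uniformly to a function $b_\lambda$. Limits of the shortest paths satisfy \eqref{E3.1}.

Suppose $\rho$ satisfies \eqref{E3.1} and $d_{\tilde C}(\rho(t),T^kx)\le r$. Then $t\le r+|\lambda k|$ and $|k|\ell\le t+r$. So $t\le r+\frac{|\lambda|}{\ell}(t+r)$, which bounds $t$ in terms of $r$. Thus $\Pi\circ\rho$ is proper.
\end{proof}

For a convex cylinder $C$ let $\Sigma(C)$ be the set of unit vectors at smooth points of $\partial C$ that point strictly into $C$. If $\tau$ parameterizes $\partial C$ by arclength, a vector $v\in\Sigma(C)$ at $\tau(s)$ has coordinates $s$ and $y=\langle v,\dot\tau(s)\rangle\in(-1,1)$. We write $|\cdot|$ for the measure $ds\,dy$, so that $|\Sigma(C)|=2L(\partial C)$. This is the flux of the Liouville measure. It is preserved by reversing vectors and by the maps that follow geodesics from one such cross section to another. The geodesics that are tangent to one of the boundary curves considered, or pass through a corner, form a null set which we disregard. If $M$ is conservative, then for almost every $v\in\Sigma(C)$ the geodesic $c_v$ returns to $\partial C$ in both time directions.

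\begin{lemma}\label{L3.3}
Let $M$ be conservative and let $C$ be a convex cylinder with $\ell(C)>0$. Then $\Int\tilde C$ contains a connected, unbounded, tame, balanced net.
\end{lemma}

\begin{proof}
For $v\in\Sigma(C)$ let $t(v)$ be the first positive time at which $c_v$ meets $\partial C$. It is finite almost everywhere, so there is $r>0$ with $|\{v\,|\,t(v)\ge r\}|<\ell(C)$. By Lemma \ref{L2.4} there is a convex cylinder $C'\subset\Int C$ with $d(C',\partial C)\ge r$ whose boundary length $L'$ satisfies
\[
\ell(C)\le\ell(C')\le L'<\tfrac43\,\ell(C').
\]
Let $b_+,b_-\colon\tilde C'\to\R$ be the functions given by Lemma \ref{L3.2} for $C'$ and $\lambda=\pm\frac34L'$. Parameterize $\partial\tilde C'$ by arclength so that $\tau(s+L')=T\tau(s)$. The derivatives $y_\pm=(b_\pm\circ\tau)'$ exist almost everywhere, are $L'$-periodic, and take values in $[-1,1]$. The set
\[
Q=\{(s,y)\in\Sigma(C')\,|\;y_\pm(s)\text{ exist and }y_-(s)<y<y_+(s)\}
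\]
satisfies
\begin{equation}\label{E3.2}
|Q|\ge\int_0^{L'}(y_+-y_-)\,ds=\tfrac32L'.
\end{equation}

Let $v$ be a lift to $\tau(s)$ of a vector in $Q$. Let $\rho_\pm$ be geodesics in $\tilde C'$ that start at $\tau(s)$ and satisfy \eqref{E3.1} for $b_\pm$. For small $\e>0$ the function $b_\pm(\rho_\pm(\e))-d_{\tilde C'}(\cdot,\rho_\pm(\e))$ touches $b_\pm$ from below at $\tau(s)$. So the first variation formula gives $\langle\dot\rho_\pm(0),\dot\tau(s)\rangle=y_\pm(s)$. Hence $v$ lies strictly between $\dot\rho_-(0)$ and $\dot\rho_+(0)$ in the closed half-circle of inward directions. Consequently:
\begin{equation}\label{E3.3}
\text{The three sectors defined by $-v$, $\dot\rho_-(0)$, $\dot\rho_+(0)$ have angles at most $\pi$.}
\end{equation}

For almost every $v\in\Sigma(C')$ the geodesic $c_{-v}$ leaves $C'$ and later returns to it. Let $\gamma_v$ be its arc up to the first return, and let $\iota(v)\in\Sigma(C')$ be the final velocity of $\gamma_v$. Then $\iota$ is a measure-preserving involution. From \eqref{E3.2} and $|\Sigma(C')|=2L'$ we obtain
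\[
|Q\cap\iota(Q)|\ge L'\ge\ell(C).
\]
Suppose $\gamma_v$ meets $\partial C$, and let $v'\in\Sigma(C)$ be the negative of its velocity at the first such time. Then $t(v')\ge r$, and $v$ is the velocity of $c_{v'}$ when it first reaches $C'$. So $v\mapsto v'$ is injective and preserves the measure. By the choice of $r$ these vectors $v$ form a set of measure less than $\ell(C)$.

Hence there is $v\in Q$ with $\iota(v)\in Q$ and $\gamma_v\subset\Int C$. Lift $\gamma_v$ to $\tilde C$ and attach geodesics $\rho_+$ and $\rho_-$ at each of its two endpoints. The resulting net is balanced by \eqref{E3.3}, and it is tame by Lemma \ref{L3.2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3.1}]
Assume that $C$ contains only countably many proper geodesics, and let $c_1,c_2,\dots$ be all their lifts to $\tilde C$. The list may be finite or empty, in which case conditions on a missing $c_n$ are void. By Lemma \ref{L2.4} there are convex cylinders $\Int C\supset C_1\supset C_2\supset\cdots$ with empty intersection such that $c_n(\R)\not\subset\tilde C_n$.

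\smallskip
\noindent Step 1: A net $G$ that blocks all the $c_n$.

Let $G_n\subset\tilde C_n$ be a net as in Lemma \ref{L3.3}. Choose $x_n\in G_n$ and a shortest path $\beta_n$ in $\tilde C_n$ from $x_n$ to $Tx_n$. The loop $\Pi(\beta_n)$ separates $C\setminus C_n$ from a neighborhood of the end. Since $\Pi\circ c_n$ meets both of these sets, there are a compact subarc $\kappa_n$ of $c_n$ and $i_n\in\N$ with the following property:
\begin{equation}\label{E3.4}
\text{Every arc uniformly close enough to $\kappa_n$ meets }\textstyle\bigcup_{|j|\le i_n}T^j\beta_n .
\end{equation}
Let $G$ be the union, over all $n$, of the nets $T^j(G_n\cup\beta_n\cup TG_n)$, $|j|\le i_n$, and of a shortest path in $\tilde C_n$ from $x_n$ to $x_{n+1}$. The $n$-th part of this union is tame and lies in $\tilde C_n$. So $G$ is a connected, unbounded, tame, balanced net in $\Int\tilde C$. Let $\alpha$ be an embedded geodesic arc from a point $\alpha(0)\in\partial\tilde C$ to $G$ whose interior misses $G\cup\partial\tilde C$.

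\smallskip
\noindent Step 2: A net $F$ that encloses $G$ from the sides.

The vectors $v\in\Sigma(C)$ for which $c_v$ reaches $\Int C_n$ before returning to $\partial C$ form an open set, which is nonempty by (P1). Almost all of these geodesics do return. So there is a geodesic arc $\eta_n$ in $\tilde C$ with both endpoints on $\partial\tilde C$ that contains a point $z_n\in\tilde C_n$. Let $\zeta_n$ be a shortest path in $\tilde C_n$ from $z_n$ to $Tz_n$. Then $H_n=\eta_n\cup\zeta_n\cup T\eta_n$ is a compact, connected, balanced net.

Since $G\cup\alpha$ is tame, there is $j_n$ such that for $|j|\ge j_n$ the net $T^jH_n$ misses $G\cup\alpha$ and the ball of radius $n$ about $\alpha(0)$. We may also assume that its points on $\partial\tilde C$ lie to the right of $\alpha(0)$ if $j\ge j_n$, and to the left if $j\le-j_n$. Then
\[
F=\bigcup_n\;\bigcup_{|j|\ge j_n}T^jH_n
\]
is a balanced net disjoint from $G\cup\alpha$, and $F\cup\partial\tilde C$ is connected.

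Let $U$ be the component of $\Int\tilde C\setminus(F\cup G)$ that contains the interior of $\alpha$. We claim that $U$ is tame. Fix $n$. Following $T^{j_n}\eta_n$ up to $T^{j_n}z_n$, and then the arcs $T^j\zeta_n$, $j\ge j_n$, we obtain a proper curve $[0,\infty)\to F$. It starts on $\partial\tilde C$ to the right of $\alpha(0)$, and apart from a compact initial piece it lies in $\tilde C_n$. It therefore separates $\alpha$ from all points of the strip $\tilde C\setminus\tilde C_n$ that lie far enough to the right. The same holds on the left. So $U\setminus\tilde C_n$ is bounded for every $n$. Hence $U$ and $\overline U$ are tame.

\smallskip
\noindent Step 3: A proper geodesic between $F$ and $G$.

The closed sets $G$ and $F\cup\partial\tilde C$ are connected and unbounded. So no Jordan curve in $U$ encloses a point of either of them, and $U$ is simply connected. Hence $\alpha$ cuts the convex polygon $\hat U$ into two pieces. The endpoints of $\alpha$ lie on different components of $\partial\hat U$, because $G$ and $F\cup\partial\tilde C$ are disjoint. Thus neither piece is compact, since the boundary of a compact piece would contain an arc in $\partial\hat U$ joining these endpoints.

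So $\hat U$ has at least two ends, and by (P2) it contains a proper geodesic. By (P3) and Step 2 its projection to $C$ is proper. Its image in $\tilde C$ is therefore one of the $c_n$. But every compact arc in $\hat U$ is a uniform limit of arcs in $U$, and these miss $G$. This contradicts \eqref{E3.4}.
\end{proof}

\section{Surfaces of infinite topological type}\label{sec4}

\begin{proposition}\label{P4.1}
Let $M$ be conservative and orientable, and suppose that $M$ has an end $e$ that is not cylindrical. Then $M$ has uncountably many proper geodesics.
\end{proposition}

\begin{proof}
An isolated planar end is cylindrical, see \cite{Ri63}. So every connected open neighborhood $U$ of $e$ with compact boundary has positive genus or contains infinitely many ends of $M$. In the first case $U$ contains a nonseparating simple closed curve $\beta$. In the second case let $\beta\subset U$ be a properly embedded line joining two distinct ends of $M$ other than $e$; it does not separate $U$ either. In both cases we take $\beta$ smooth. There is a closed curve $\delta\subset U$ crossing $\beta$ exactly once, and $\beta\cup\delta$ misses a neighborhood of $e$.

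Using Lemma \ref{L2.3} we now choose inductively neighborhoods $U_1,U_2,\dots$ of $e$, and curves $\beta_n,\delta_n\subset U_n$ as above, such that:
\begin{itemize}
\item[(i)] $U_n$ is a component of the complement of a compact balanced net,
\item[(ii)] $\overline U_{n+1}\subset U_n\setminus(\beta_n\cup\delta_n)$ and $\bigcap_n\overline U_n=\emptyset$.
\end{itemize}
Put $U_0=M$ and $\max\emptyset=0$. For every finite set $S\subset\{1,2,\dots\}$ let $V_S$ be a copy of $\hat U_{\max S}$, cut open along all the $\beta_n$ it contains. It is connected, since $\delta_n$ joins the two sides of $\beta_n$ and misses the other $\beta_i$. For every $S$ and every $n>\max S$ glue $V_S$ to $V_{S\cup\{n\}}$ crosswise along $\beta_n$. This uses every cut exactly once and gives a connected surface $P$ with a local isometry $P\to M$. Only finitely many of the $V_S$ have points over a given compact set. So by (P3) the map $P\to M$ is proper and $P$ is a convex polygon.

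The preimage of $U_{n+1}$ in $P$ has compact frontier. It is the disjoint union of $2^n$ unbounded open sets $Y_{n,A}$, $A\subset\{1,\dots,n\}$, where $Y_{n,A}$ is the part lying in the $V_S$ with $S\cap\{1,\dots,n\}=A$. Moreover $Y_{n,A}$ contains both $Y_{n+1,A}$ and $Y_{n+1,A\cup\{n+1\}}$. Hence $P$ has uncountably many ends, and by (P2) it has uncountably many proper geodesics. They project to proper geodesics of $M$, and each geodesic of $M$ has only finitely many lifts to $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
A geodesic in a finite covering of $M$ is proper if and only if its projection is. So Lemma \ref{L2.1} and Proposition \ref{P4.1} apply to $M$, or to its orientation covering if $M$ is not orientable. They show that all ends of this surface are cylindrical. Its space of ends is then compact and discrete, hence finite, so the surface has finite topological type. The same follows for $M$. By Lemmas \ref{L2.1} and \ref{L2.4} and Proposition \ref{P3.1}, no end of $M$ is thick.
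\end{proof}

\section{Thin ends}\label{sec5}

Theorem \ref{T1} will follow from Theorem \ref{T2} and the next proposition.

\begin{proposition}\label{P5.1}
Suppose that $M$ has a thin end, and that $M$ is a plane or has at least two ends. Then $M$ has infinitely many proper geodesics.
\end{proposition}

Until this is proved \emph{we assume that $M$ is as in Proposition \ref{P5.1} and has only finitely many proper geodesics}, possibly none.

Here is the idea. We consider curves that come from infinity, wind $k$ times around the thin end, and return to infinity, and we shorten them by Birkhoff's process \cite{Bi17}. The process tends to undo the windings. Since the end is thin, removing a winding releases almost no energy when $k$ is large. Since there are only finitely many proper geodesics, it costs a definite amount. So most of the windings stay. A topological argument then gives a curve that converges to a new proper geodesic.

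By Lemmas \ref{L2.1} and \ref{L2.4} there is a convex cylinder $C$ with $\ell(C)=0$. Fix a length-minimizing geodesic $\sigma\colon[0,\infty)\to M$ with $p=\sigma(0)\in\Int C$. If $M$ is a plane we choose $\sigma$ inside $\Int C$. Otherwise we let $\sigma$ converge to an end different from that of $C$.

Let $\theta\colon C\cong\R/\Z\times[0,\infty)\to\R/\Z$ be the projection. The \emph{winding} of a path in $C$ is the increment of a continuous real lift of $\theta$ along it. Paths in $C$ of bounded length that meet a fixed compact set have bounded winding. Let $J_k$ be a shortest loop in $C$ based at $p$ with winding $k$, and let $L_k$ be its length. By (P1) we have $J_k\subset\Int C$.

\begin{lemma}\label{L5.2}
As $k\to\infty$ we have $L_k\to\infty$ and $L_{k+1}-L_k\to0$.
\end{lemma}

\begin{proof}
The first claim holds because loops at $p$ of bounded length have bounded winding. Since $\ell(C)=0$ we also have $L_k/k\to0$. Given $\e>0$, Lemma \ref{L2.4} provides a convex cylinder $C'\subset\Int C\setminus\{p\}$ with $L(\partial C')<\e$. In the compact annulus $C\setminus\Int C'$ the length of a loop is at least a fixed positive multiple of its winding. So $J_k$ meets $\partial C'$ for all large $k$. Inserting $\partial C'$ into $J_k$, with either orientation, gives $L_{k\pm1}\le L_k+\e$.
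\end{proof}

By Lemma \ref{L5.2} there are numbers $N_k\to\infty$ such that
\begin{equation}\label{E5.1}
L_j\ge L_k-1\quad\text{whenever }|j-k|\le2N_k .
\end{equation}

Next we fix some data that do not depend on $k$. Choose $a\ge3$ with $d_C(p,x)\le a$ for all $x\in\partial C$, and a continuous family of $1$-Lipschitz loops $\beta_s\colon[0,a]\to M$, $s\in[0,1]$, based at $p$. If $M$ is a plane we require that $\beta_0$ is constant and that $\beta_1$ is a loop in $C$ with winding $1$. This is possible for large $a$, since $M$ is simply connected. Otherwise we let all $\beta_s$ be constant. Put $R=7a$.

Cover $M$ by a family $\mathcal O$ of strongly convex open balls $O$ such that $O\cap C$ and $O\cap\Int C$ are convex or empty, and such that $\theta(O\cap C)$ has diameter less than $\frac14$. Using Lebesgue numbers of $\mathcal O$ on compact sets, choose a strictly increasing sequence $(t_i)_{i\in\Z}$, unbounded in both directions, with $t_{i+1}-t_i\le\frac12$ and with the following property:
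\begin{equation}\label{E5.2}
\text{\parbox{.85\textwidth}{If $d(p,x)\le R+|t_i|$, then the closed ball of radius $t_{i+2}-t_{i-2}$ about $x$ lies in a member of $\mathcal O$.}}
\end{equation}

Now let $k$ be large. Choose an even index $i_0$ such that $h=-t_{i_0}$ satisfies
\[
L_k\le2h\le L_k+2 .
\]
We subdivide $\R$ by the points $\pm(h+t_i)$, $i\ge i_0$, and call such a point even or odd according to the parity of $i$. For a curve $\gamma\colon\R\to M$ we put
\[
\gamma^\pm(t)=\gamma(\pm(h+t)).
\]
In the parameter of $\gamma^\pm$ the subdivision points in $[-h,\infty)$ are the $t_i$, whatever the value of $k$.

Let $\gamma\colon\R\to M$ be $1$-Lipschitz with $d(p,\gamma(\pm h))\le R$. Replace its arcs between consecutive even points by shortest paths of constant speed. Then do the same to the new curve between consecutive odd points, and call the result $\B\gamma$. By \eqref{E5.2} the arc of $\gamma$ spanning three consecutive even points lies in a member of $\mathcal O$. So $\B\gamma$ is well defined and has the following properties.
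\begin{itemize}
\item[(B1)] $\B\gamma$ is $1$-Lipschitz and depends continuously on $\gamma$ with respect to locally uniform convergence. The point $\B\gamma(t)$ depends only on $\gamma|_{[t-2,t+2]}$.
\item[(B2)] The points $\gamma(t)$ and $\B\gamma(t)$ have distance at most $2$ and lie in a common member of $\mathcal O$.
\item[(B3)] If $\gamma([t-2,t+2])$ lies in $C$, or in $\Int C$, then so does $\B\gamma(t)$.
\end{itemize}

\begin{definition}
A $1$-Lipschitz curve $\gamma\colon\R\to M$ is admissible if
\begin{itemize}
\item[(i)] $\gamma(t)=\sigma(|t|-h-a)$ for all sufficiently large $|t|$, and
\item[(ii)] $\gamma|_{[-h+R,h-R]}$ lies in $\Int C$ and its winding $w(\gamma)$ satisfies $|w(\gamma)-k|\le N_k$.
\end{itemize}
An admissible curve is anchored if both $\gamma([0,\infty))$ and $\gamma((-\infty,0])$ meet $\partial C$.
\end{definition}

For a $1$-Lipschitz curve satisfying (i) the triangle inequality gives
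\begin{equation}\label{E5.3}
d(p,\gamma(t))\ge|t|-h-a\quad\text{for all }t\in\R ,
\end{equation}
and the energy deficit
\[
\Delta(\gamma)=\int_\R(1-|\dot\gamma|^2)\,dt
\]
is finite and nonnegative. Condition (i) is preserved by $\B$. The difference $\Delta(\B\gamma)-\Delta(\gamma)$ is the sum of the amounts of energy $\int|\dot\gamma|^2$ saved in the individual replacements, so it is nonnegative.

\begin{lemma}\label{L5.4}
For all large $k$ every anchored curve $\gamma$ has the following properties.
\begin{itemize}
\item[(a)] $d(p,\gamma(\pm h))\le6a$, and $\gamma(t)\in\Int C$ for $|t|<h-5a$.
\item[(b)] $\Delta(\gamma)\le14a$.
\end{itemize}
Moreover, for every $t\ge R$ there is $k(t)$ such that for $k\ge k(t)$ every anchored curve satisfies
\begin{itemize}
\item[(c)] $d_C(p,\gamma^\pm(-t))\ge t-4a$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u<0<v$ be the times closest to $0$ at which $\gamma$ meets $\partial C$. By \eqref{E5.3} we have $|u|,v\le h+2a$. Close up $\gamma|_{[u,v]}$ to a loop at $p$ by two paths in $C$ of length at most $a$. This loop arises from $\gamma|_{[-h+R,h-R]}$ by adding two paths of length at most $R+3a$ that end at $p$. So its winding differs from $w(\gamma)$ by at most a constant independent of $k$. For large $k$ we can therefore apply \eqref{E5.1}, and we obtain
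\begin{equation}\label{E5.4}
v-u\ge L(\gamma|_{[u,v]})\ge L_k-1-2a\ge2h-3a .
\end{equation}
Hence $|u|$ and $v$ lie in $[h-5a,h+2a]$, which proves (a).

For large $r$ each of the arcs $\gamma|_{[-r,u]}$ and $\gamma|_{[v,r]}$ has length at least $r-h-2a$, by \eqref{E5.3}. Together with \eqref{E5.4} this gives $\int_{-r}^r(1-|\dot\gamma|)\,dt\le7a$. Since $1-|\dot\gamma|^2\le2(1-|\dot\gamma|)$, we get (b).

For (c) close up $\gamma|_{[u,h-t]}$ to a loop at $p$ by shortest paths in $C$. The winding of this loop differs from $w(\gamma)$ by at most a constant depending on $t$ but not on $k$. So for $k\ge k(t)$ inequality \eqref{E5.1} yields
\[
2h-3\le a+(h-t-u)+d_C(p,\gamma(h-t))\le2h+3a-t+d_C(p,\gamma^+(-t)).
\]
The proof for $\gamma^-$ is the same.
\end{proof}

Let $k$ be large and let $\gamma$ be anchored. By (a) the curve $\B\gamma$ is defined, and by (B3) it maps $[-h+R,h-R]$ into $\Int C$. So $w(\B\gamma)$ is defined, and (B2) implies
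\begin{equation}\label{E5.5}
|w(\B\gamma)-w(\gamma)|<\tfrac12 .
\end{equation}
The four curves $\gamma^\pm$, $(\B\gamma)^\pm$ belong to
\[
\mathcal X=\{\xi\colon\R\to M\,|\;\xi\text{ is $1$-Lipschitz},\ d(p,\xi(0))\le R,\ \xi(-R)\in C\}.
\]
With the topology of locally uniform convergence $\mathcal X$ is a compact metrizable space, and it does not depend on $k$.

Let $\mathcal K\subset\mathcal X$ be the set of proper unit speed geodesics in $\mathcal X$. For a proper geodesic $c$ the set of $s\in\R$ with $c(\cdot+s)\in\mathcal X$ is compact. So by our finiteness assumption $\mathcal K$ is homeomorphic to a compact subset of $\R$, and every continuous map $\mathcal K\to\R/\Z$ has a continuous real lift. By Tietze's theorem a lift of $\xi\mapsto\theta(\xi(-R))$ on $\mathcal K$ extends to a function on $\mathcal X$, which near $\mathcal K$ can be corrected to an exact lift. We obtain a compact neighborhood $\mathcal N$ of $\mathcal K$ in $\mathcal X$ and a continuous function $\vartheta\colon\mathcal N\to\R$ with
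\begin{equation}\label{E5.6}
\vartheta(\xi)\equiv\theta(\xi(-R))\pmod 1 .
\end{equation}
Let $\Theta\ge0$ be a bound for $|\vartheta|$.

\begin{lemma}\label{L5.5}
There is $\mu>0$ such that the following holds for all large $k$. If $\gamma$ is anchored and $\Delta(\B\gamma)-\Delta(\gamma)<\mu$, then $\gamma^\pm$ and $(\B\gamma)^\pm$ lie in $\mathcal N$, and the quantity
\[
w^*(\gamma)=w(\gamma)-\vartheta(\gamma^+)+\vartheta(\gamma^-)
\]
satisfies $w^*(\B\gamma)=w^*(\gamma)$.
\end{lemma}

\begin{proof}
Otherwise there are $k_n\to\infty$ and curves $\gamma_n$, anchored for $k=k_n$, that violate the conclusion and satisfy $\Delta(\B\gamma_n)-\Delta(\gamma_n)\to0$. We may assume that $\gamma_n^\pm$ converges to some $\xi^\pm\in\mathcal X$.

The energy saved by replacing a curve $\xi$ on $[t_i,t_{i+2}]$ by a shortest path is
\[
\int_{t_i}^{t_{i+2}}|\dot\xi|^2\,dt-\frac{d(\xi(t_i),\xi(t_{i+2}))^2}{t_{i+2}-t_i}.
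\]
This expression is lower semicontinuous in $\xi$, and it vanishes only for shortest paths of constant speed. Hence the first round of replacements does not change $\xi^\pm$. So the curves obtained from $\gamma_n^\pm$ in the first round also converge to $\xi^\pm$, and the second round does not change $\xi^\pm$ either. Thus $\xi^\pm$ is a geodesic of constant speed, and $(\B\gamma_n)^\pm\to\xi^\pm$.

By \eqref{E5.3} and Lemma \ref{L5.4}(c) we have, for all $t\ge R$,
\[
d(p,\xi^\pm(t))\ge t-a,\qquad\xi^\pm(-t)\in C,\qquad d_C(p,\xi^\pm(-t))\ge t-4a .
\]
So $\xi^\pm$ has unit speed and is proper, that is, $\xi^\pm\in\mathcal K$. For large $n$ it follows that $\gamma_n^\pm,(\B\gamma_n)^\pm\in\mathcal N$ and $|\vartheta((\B\gamma_n)^\pm)-\vartheta(\gamma_n^\pm)|<\frac14$. Then \eqref{E5.5} gives $|w^*(\B\gamma_n)-w^*(\gamma_n)|<1$. Both numbers are integers by \eqref{E5.6}, so they are equal. This contradicts the choice of $\gamma_n$.
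\end{proof}

We now define the curves to be shortened. For $z=(s^+,s^-)\in[0,1]^2$ let $\gamma_0^z|_{[-h,h]}$ be the loop $J_k$, traversed with constant speed, and put
\[
\gamma_0^z(\pm(h+t))=\begin{cases}\beta_{s^\pm}(t),&\text{for }0\le t\le a,\\ \sigma(t-a),&\text{for }t\ge a.\end{cases}
\]
Then $|w(\gamma_0^z)-k|$ is bounded independently of $k$ and $z$. So $\gamma_0^z$ is admissible for large $k$. If $\gamma_n^z$ is anchored we set $\gamma_{n+1}^z=\B\gamma_n^z$. Otherwise the sequence ends with $\gamma_n^z$.

\begin{lemma}\label{L5.6}
If $k$ is large, then for every $z\in[0,1]^2$ all terms of the sequence $(\gamma_n^z)$ are admissible, and the sequence is finite.
\end{lemma}

\begin{proof}
We omit $z$ from the notation. Suppose $\gamma_0,\dots,\gamma_n$ are anchored. Call the step from $\gamma_i$ to $\gamma_{i+1}$ large if $\Delta(\gamma_{i+1})-\Delta(\gamma_i)\ge\mu$. Since $0\le\Delta(\gamma_0)\le\dots\le\Delta(\gamma_n)\le14a$, at most $14a/\mu+1$ of the steps $i=0,\dots,n$ are large. Each of them changes $w$ by less than $\frac12$. The remaining steps form at most $14a/\mu+2$ blocks of consecutive steps. Along each block $w^*$ is constant by Lemma \ref{L5.5}, so the whole block changes $w$ by at most $4\Theta$. Hence
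\[
|w(\gamma_{n+1})-w(\gamma_0)|\le\left(\frac{14a}{\mu}+2\right)\left(\frac12+4\Theta\right).
\]
The right hand side does not depend on $k$, $n$ or $z$. Since $N_k\to\infty$, the curve $\gamma_{n+1}$ is admissible if $k$ is large.

Suppose the sequence is infinite. Then $\Delta(\gamma_{n+1})-\Delta(\gamma_n)\to0$. As in the proof of Lemma \ref{L5.5}, a subsequence of the $\gamma_n$ converges to a geodesic $c$ of constant speed. By \eqref{E5.3} it has unit speed and is proper. Moreover $d(p,c(\pm h))\le R$. But there are only finitely many proper geodesics, so the time between two visits of a proper geodesic to the closed ball of radius $R$ about $p$ is bounded by a constant. For large $k$ this contradicts $2h\ge L_k\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P5.1}]
Fix $k$ as in Lemma \ref{L5.6}. For every $z$ the last term of $(\gamma_n^z)$ is admissible but not anchored. We derive a contradiction from this.

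Case (a): $M$ has at least two ends. An admissible curve $\gamma$ satisfies $\gamma(0)\in C$, and $\gamma(t)\notin C$ for large $|t|$ by the choice of $\sigma$. So every admissible curve is anchored, a contradiction.

Case (b): $M$ is a plane. Let $Z_n\subset[0,1]^2$ be the set of $z$ for which $\gamma_n^z$ is defined. By \eqref{E5.3} these curves can meet $\partial C$ only at times $|t|\le h+2a$. It follows by induction that $Z_n$ is compact and that $\gamma_n^z$ depends continuously on $z\in Z_n$. The sets $Z_n$ decrease and have empty intersection, so only finitely many of them are nonempty. Hence the sets
\[
Z_n^\pm=\{z\in Z_n\,|\;\gamma_n^z(\pm t)\in C\text{ for all }t\ge0\},\qquad Z^\pm=\bigcup_nZ_n^\pm
\]
are compact. Since the last term of each sequence is not anchored, we have
\begin{equation}\label{E5.7}
Z^+\cup Z^-=[0,1]^2 .
\end{equation}

We define continuous functions $m^\pm\colon Z^\pm\to\Z$. Fix a real lift $\tilde\theta_\sigma$ of $\theta\circ\sigma$. Fix also a real lift $y_0$ of $\theta(\gamma_0^z(0))$, a point which does not depend on $z$. For $z\in Z_{n+1}$ let $y_{n+1}(z)$ be the lift of $\theta(\gamma_{n+1}^z(0))$ with $|y_{n+1}(z)-y_n(z)|<\frac14$, see (B2). For $z\in Z_n^\pm$ lift $t\mapsto\theta(\gamma_n^z(\pm t))$, $t\ge0$, with initial value $y_n(z)$. For $t\ge h+a+2n$ we have $\gamma_n^z(\pm t)=\sigma(t-h-a)$, so there the lift equals
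\[
\tilde\theta_\sigma(t-h-a)+m_n^\pm(z)
\]
for an integer $m_n^\pm(z)$. This integer depends continuously on $z\in Z_n^\pm$.

Let $z\in Z_n^\pm\cap Z_{n+1}$. Then $\gamma_n^z(\pm t)\in C$ for all $t\ge-2$, so $z\in Z_{n+1}^\pm$ by (B3). By (B2) the lifts for $n$ and $n+1$ differ everywhere by less than $\frac14$. Hence $m_{n+1}^\pm(z)=m_n^\pm(z)$. So the finitely many functions $m_n^\pm$ fit together to a continuous function $m^\pm$ on $Z^\pm$.

The sides $\{s^\pm=0\}$ and $\{s^\pm=1\}$ of the square lie in $Z_0^\pm$. By the choice of $\beta_0$ and $\beta_1$ there are integers $q^\pm$ such that $m^\pm=q^\pm$ on the first of these sides and $m^\pm=q^\pm+1$ on the second. Extend $m^\pm-q^\pm-\frac12$ to a continuous function $f^\pm\colon[0,1]^2\to\R$. Then $f^\pm<0$ on $\{s^\pm=0\}$ and $f^\pm>0$ on $\{s^\pm=1\}$. By the Poincar\'e--Miranda theorem $f^+$ and $f^-$ have a common zero. Since $f^\pm$ has no zero on $Z^\pm$, this contradicts \eqref{E5.7}.
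\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose $M$ has only finitely many proper geodesics. By Theorem \ref{T2} it has finite topological type and its ends are thin. By Proposition \ref{P5.1} it has one end and is not a plane. So $M$ is homeomorphic to a closed surface $N\neq S^2$ with one point removed. A connected double covering of $N$ gives a double covering of $M$ with two thin ends and finitely many proper geodesics. This contradicts Proposition \ref{P5.1}.
\end{proof}

\section{Earlier results and open problems}\label{sec6}

For surfaces other than the plane, the cylinder and the M\"obius band, results on the number of proper geodesics go back to J.~Hadamard \cite{Ha98} and M.~Wojtkowski \cite{Wo82}. The main content of Theorem \ref{T1} lies in the three remaining cases.

For planes, Question \ref{Q1} had been answered in the following situations, which are surveyed in \cite[Section 4]{BS22}. If the total curvature exists and there is no simple closed geodesic, then a proper injective geodesic passes through every point \cite{Ban81a,Ban81b}. If the total curvature exists and is negative, there are uncountably many length-minimizing geodesics \cite{SST03}. For asymptotically conical planes of nonnegative curvature, A.~Carlotto and C.~De Lellis \cite{CDL19} obtain uncountably many proper injective geodesics by a min-max method. Unlike Theorem \ref{T1}, these results also give information on the shape of the geodesics.

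Theorem \ref{T2} may be compared with a theorem of J.~L.~Fern\'andez and M.~V.~Meli\'an \cite{FM01} on oriented surfaces of constant curvature $-1$. There the set of directions at a point whose geodesics escape in forward time is countable if the area is finite, and has Hausdorff dimension one otherwise.

The geodesics constructed in Section \ref{sec5} are analogous to the two-bump homoclinic orbits of \cite{Se92,CZR91}. In those papers the bumps are held apart by the periodic time dependence of the system, while here they are held apart by their winding around the end. Variational methods for orbits homoclinic to infinity have been used in celestial mechanics by J.~Paradela and S.~Terracini \cite{PT22}. In many such problems infinitely many bumps can be glued together. Our energy bound grows with the number of bumps, so the following question remains.

\begin{question}
Let $M$ be a complete plane with only countably many proper geodesics. Does its geodesic flow have a compact invariant set of positive topological entropy?
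\end{question}

Our convex barriers exist because geodesics separate a surface locally, and because the reverse of a geodesic is a geodesic. Without either of these properties we do not know how to find even one proper geodesic.

\begin{question}
Does every complete, noncompact Riemannian manifold of dimension at least three have a proper geodesic? Does every forward and backward complete Finsler plane have one?
\end{question}

\appendix
\section{Proof of Proposition \ref{P1}}

We use the focusing caps of V.~Donnay \cite{Do88}, see also K.~Burns and M.~Gerber \cite{BG89}. Lemma \ref{LA.1} is their invariance of a cone of Jacobi fields. We include the short proof.

Let $\chi\colon[0,\infty)\to[0,1]$ be smooth and nonincreasing, equal to $1$ near $0$, positive on $[0,1)$ and zero on $[1,\infty)$. Let $f$ solve $f''+\lambda\chi f=0$ with $f(0)=0$ and $f'(0)=1$, where $\lambda>0$ is the smallest number for which $f'(1)=0$. Then $f'>0$ on $[0,1)$, and $f$ is constant on $[1,\infty)$. In polar coordinates, $dr^2+f(r)^2d\phi^2$ is a smooth metric of curvature $\lambda\chi(r)$. It consists of the \emph{cap} $\{r\le1\}$ followed by a flat cylinder. We regard normal Jacobi fields along a geodesic as real solutions of $J''+KJ=0$, where $K$ is the curvature along the geodesic.

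\begin{lemma}\label{LA.1}
A geodesic that enters the cap from outside leaves it again. If it enters at time $-b$ and leaves at time $b$, then $(JJ')(b)\ge(JJ')(-b)$ for every normal Jacobi field $J$.
\end{lemma}

\begin{proof}
Clairaut's integral shows that the geodesic leaves the cap, and that $r$ is even on $[-b,b]$ and increasing on $[0,b]$. So $K$ is even and $K'\le0$ on $[0,b]$. The normal component of the Killing field $\partial_\phi$ gives an odd Jacobi field $J_1$, positive on $(0,b]$, with $J_1'=f'\circ r$. In particular $J_1'(0)>0$ and $J_1'(\pm b)=0$. Let $J_2$ be the even Jacobi field with $J_2(0)=1$.

The function $W=J_1''J_2-J_1'J_2'$ satisfies $W(0)=0$ and $W'=-K'J_1J_2$. If $J_2$ were positive on $[0,b]$, then $W\ge0$ there and $J_1'/J_2$ would be nondecreasing, contrary to $J_1'(b)=0$. So $J_2$ has a zero in $(0,b]$. It has only one, by Sturm's separation theorem, and hence $J_2(b)\le0$. The Wronskian $J_1'J_2-J_1J_2'$ is a positive constant, so $J_2'(b)<0$. For $J=xJ_1+yJ_2$ we obtain
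\[
(JJ')(b)-(JJ')(-b)=2y^2J_2(b)J_2'(b)\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
The complete hyperbolic thrice-punctured sphere has three disjoint cusps $[0,\infty)\times\R/\Z$ with metric $dr^2+e^{-2r}d\theta^2$. In two of them replace $e^{-r}$ by a positive convex function that agrees with $e^{-r}$ near $0$ and is eventually constant. Cut off the two resulting flat cylinders and close them with rescaled copies of the cap. We obtain a complete plane with one cusp, whose curvature is nonpositive outside the two caps.

A geodesic that stays in the cusp for all large times is a meridian $\theta=\mathrm{const}$ for these times. So every proper geodesic is one of the geodesics $c_\theta$, $\theta\in\R/\Z$, defined by $c_\theta(t)=(-t,\theta)$ for $t\le0$. Moreover its parameter $\theta$ belongs to one of the closed sets
\[
A_n=\{\theta\,|\;c_\theta|_{[n,\infty)}\text{ is an outgoing meridian of the cusp}\},\qquad n\in\N .
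\]
The Jacobi field $J$ of the family $c_\theta$ equals $e^t$ for $t\le0$. Outside the caps we have $(JJ')'=(J')^2-KJ^2\ge0$. By Lemma \ref{LA.1} it follows that $JJ'>0$ whenever $c_\theta$ is outside the caps.

Suppose $\theta$ is an accumulation point of $A_n$. Then the curve $\theta\mapsto\dot c_\theta(n+1)$ is tangent there to the surface of outgoing meridian vectors. This means that $J'(n+1)=-J(n+1)$, which is impossible. Hence every $A_n$ is finite, and there are only countably many proper geodesics.
\end{proof}

\end{document}
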